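\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\dd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\CO}{\mathcal{CO}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}
\title{Stein fillability of toric Calabi--Yau links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which isolated Gorenstein toric threefold singularities have a Stein fillable link. The link is Stein fillable exactly when the singularity is smoothable, that is, when its lattice polygon is a Minkowski sum of primitive segments and unimodular triangles. In particular, none of the Sasaki--Einstein manifolds $Y^{p,q}$ is Stein fillable. We read the Minkowski decomposition off the disk potential of a Lagrangian torus near the boundary of the filling. Classes of degree three force the potential to factor, and an estimate on the valuations of the eigenvalues of a quantum action shows that each factor is rigid.
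\end{abstract}

\tableofcontents

\section{Introduction}

The link of an isolated singularity is a contact manifold, and the Milnor fiber of any smoothing is a Stein filling of it. One would like to know how close this construction comes to producing all Stein fillings. The link of a normal surface singularity is Stein fillable whether or not a smoothing exists \cite{bogomolov-o}. For toric surface singularities, Lisca and N\'emethi--Popescu-Pampu showed that every Stein filling is diffeomorphic to a Milnor fiber \cite{lisca, nemethi-p}.

In higher dimensions even the existence of a Stein filling is poorly understood. Most known obstructions are topological \cite{e-k-p, popescu, b-c-s}. The closest results that use holomorphic curves are due to Zhou and to Kwon--Oba. Zhou excluded exact fillings for many terminal quotient singularities, and asked how fillability relates to the algebraic geometry of such quotients \cite{zhou-rp, zhou-quotient}. Kwon--Oba excluded Stein fillings of certain circle bundles over rational ruled surfaces \cite{kwon-o}. Links of toric singularities are always strongly fillable \cite{marinkovic}. To our knowledge their Stein fillability has remained open, even in the five-dimensional Calabi--Yau case. This is the case that we settle.

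Let $P\subset\RR^2$ be a convex lattice polygon with vertices $p_1,\dots,p_N$ in cyclic order. Assume that the edge vectors $e_j=p_{j+1}-p_j$ are primitive. The cone over $P\times\{1\}$ defines an affine toric threefold $Z_P$ that is smooth away from its fixed point, and every isolated Gorenstein toric threefold singularity has this form. Denote the link by $Y_P$. These links are precisely the toric contact five-manifolds of Reeb type with vanishing first Chern class \cite{lerman, abreu-m}, and all of them carry Sasaki--Einstein metrics \cite{f-o-w}. Altmann showed that the deformations of $Z_P$ are governed by the Minkowski decompositions of $P$ \cite{altmann}.

Our approach comes from the work of Venkatesh on negative line bundles \cite{venkatesh}, which refines a computation of Ritter \cite{ritter}. Venkatesh showed that the Floer theory of an annulus subbundle retains exactly those eigenvalues of a quantum action whose valuations lie in a prescribed window. In the mirror, these correspond to the critical points of a superpotential on an affinoid domain. We use this idea in the opposite direction. Near the boundary of an unknown filling there is a known Lagrangian torus. The critical points in the affinoid domain over this torus give eigenvalues of a quantum action, and bounding the valuations of these eigenvalues constrains the superpotential of the filling.

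A lattice triangle is called \emph{unimodular} if its edge vectors generate $\ZZ^2$.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item The contact manifold $Y_P$ is Stein fillable.
\item The singularity $Z_P$ is smoothable.
\item The polygon $P$ is a Minkowski sum of primitive segments and unimodular triangles.
\end{enumerate}
\end{theorem}

\begin{remark}
The equivalence of (2) and (3) is due to Altmann \cite{altmann}; see also \cite{gross}. The Milnor fiber shows that (2) implies (1). We prove that (1) implies (3).
\end{remark}

The proof attaches a definite decomposition to each filling, and most of it applies to Liouville domains. Let $\beta_1,\dots,\beta_N$ be the standard basis of $\QQ^N$. The group $H_2(Y_P;\QQ)$ is the kernel of the map $\beta_j\mapsto(p_j,1)$. A decomposition of $P$ into lattice Minkowski summands $P_B$ partitions the edges of $P$ into blocks $B$, and each block defines a class
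\begin{equation}\label{eq:kappa}
\kappa_B=\sum_{j\in B}(\beta_{j+1}-\beta_j)\in H_2(Y_P;\QQ).
\end{equation}

\begin{theorem}\label{thm:liouville}
Let $W$ be a Liouville filling of $Y_P$ whose first Chern class is torsion. There is a unique Minkowski decomposition of $P$ into lattice segments and lattice triangles, up to translating the summands, such that the classes $\kappa_B$ span the kernel of
\[
H_2(Y_P;\QQ)\longrightarrow H_2(W;\QQ).
\]
If $W$ is Stein and there are $s$ summands, then the triangles are unimodular and $b_2(W)=N-s-2$.
\end{theorem}

\begin{corollary}\label{cor:ypq}
Suppose that $Y_P$ is diffeomorphic to $S^2\times S^3$. If $Y_P$ has a Stein filling, or a Liouville filling with torsion first Chern class, then $Z_P$ is the ordinary double point. In particular, the Sasaki--Einstein manifolds $Y^{p,q}$ of \cite{g-m-s-w}, with $0<q<p$ coprime, have no such fillings.
\end{corollary}

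\begin{remark}
No topological obstruction can give Corollary \ref{cor:ypq}. All of these manifolds have the same almost contact structure as the unit cotangent bundle of $S^3$.
\end{remark}

\begin{remark}
We do not treat Liouville fillings with non-torsion first Chern class, and we exclude non-unimodular triangles only for Stein fillings. The restriction to dimension five enters in Lemma \ref{lem:fan}, which uses unimodular triangulations of the plane.
\end{remark}

\subsection{Outline of paper}
Section \ref{sec:floer} collects the Lagrangian Floer theory that we need. In Section \ref{sec:toric} we glue a filling into a toric variety and describe the resulting disk potentials. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}. In Section \ref{sec:minkowski} we deduce Theorem \ref{thm:liouville} and Corollary \ref{cor:ypq}, and give examples.

\section{Floer theory}\label{sec:floer}

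In this section $(X,\omega)$ is a symplectic six-manifold with finitely generated homology, $J$ is a compatible almost-complex structure, and $L\subset X$ is a Lagrangian torus with its invariant spin structure. The Maslov index is denoted by $\mu$. A \emph{nodal curve} is a connected stable holomorphic curve of genus zero that is closed or has boundary on $L$.

\subsection{The pearl complex}

Suppose first that $X$ is closed, that $L$ is monotone, and that $J$ is generic. For $\beta\in H_2(X,L)$ with $\mu(\beta)=2$, the unparametrized disks of class $\beta$ form a closed oriented surface. Let $n_\beta$ be the signed number of these disks whose boundary passes through a generic point of $L$.

A class $b\in H^3(X,L)$ is dual to a locally finite three-cycle $\Gamma$ disjoint from $L$. The disks of class $\beta$ with an interior marked point on $\Gamma$ form a closed one-manifold. Their boundaries sweep out a two-cycle in $L$, whose Poincar\'e dual we denote by $a_\beta(b)\in H^1(L)$. It depends linearly on $b$. The two-cycle is a sum of tori, each containing a circle of class $\dd\beta$. Its class in $H_2(L)=\Lambda^2H_1(L)$ is therefore divisible by $\dd\beta$, and so
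\begin{equation}\label{eq:divfree}
\la a_\beta(b),\dd\beta\ra=0.
\end{equation}

Fix a field $\Bbbk$. Let $R\subset\Bbbk[H_2(X,L)]$ be spanned by $1$ and by the monomials $e^\beta$ with $\omega(\beta)>0$. A perfect Morse function on $L$ defines the \emph{pearl complex}
\[
C=H^*(L;\Bbbk)\otimes R,
\]
in which $e^\beta$ has degree $\mu(\beta)$. In the following statement, sums run over classes of Maslov index two, and each formula holds up to one overall sign.

\begin{theorem}[Biran--Cornea \cite{biran-c1, biran-c2}]\label{thm:bc}
The differential $d$ on $C$ has the following properties.
\begin{enumerate}
\item It is a derivation for a product on $C$ that deforms the cup product. It vanishes on the unit, and for $a\in H^1(L)$,
\[
da=\sum_\beta n_\beta\la a,\dd\beta\ra e^\beta.
\]
\item There is a unital ring homomorphism $\CO:QH^*(X;R)\rightarrow H(C,d)$.
\item The images under $\CO$ of $\alpha\in H^2(X,L)$ and $b\in H^3(X,L)$ are represented by the cocycles
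\[
\sum_\beta n_\beta\,\alpha(\beta)\,e^\beta\qquad\text{and}\qquad\sum_\beta a_\beta(b)\,e^\beta.
\]
\end{enumerate}
\end{theorem}

Here $\CO$ is the quantum module action on the unit. Item (3) is its definition, evaluated on a cycle disjoint from $L$. Constant disks cannot meet such a cycle, and the degree leaves room for only one disk of Maslov index two.

\subsection{Admissible triples}

We need these structures on open manifolds that contain spheres of Chern number zero. Call $(X,L,J)$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] For every compact set $X_0\supset L$ there is a compact set $X_1$ such that, whenever $J'=J$ outside $X_0$, every nodal $J'$-curve that meets $X_0$ lies in $X_1$.
\item[(A2)] Every non-constant $J$-sphere has $c_1\geq0$ and is disjoint from $L$.
\item[(A3)] Every non-constant $J$-disk has $\mu\geq2$.
\item[(A4)] The form $\omega$ takes integer values on $H_2(X,L)$.
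\end{enumerate}
The next Lemma is the usual passage from the monotone to the semipositive case \cite{hofer-s, mcduff-s}. On closed manifolds, \cite{fooo} constructs $\CO$ without any positivity assumption.

\begin{lemma}\label{lem:semipositive}
Let $(X,L,J)$ be admissible and let $E>0$. For a small generic perturbation $J'$ of $J$ on a large compact set, Theorem \ref{thm:bc} holds modulo classes of area at least $E$. The numbers $n_\beta$ with $\omega(\beta)<E$ do not depend on $J'$, and only finitely many are non-zero.
\end{lemma}

\begin{proof}
The proof of Theorem \ref{thm:bc} uses moduli spaces of dimension at most one. The curves involved meet a fixed compact set, which contains $L$ and carries the homology of $X$. By (A1) and Gromov compactness, as $J'\rightarrow J$ the curves of area less than $E$ converge to nodal $J$-curves in a fixed compact set. We may thus assume that they lie in the region where $J'$ is generic, that they represent finitely many classes, and that (A2) and (A3) hold for their components.

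Monotonicity is used in three ways. It bounds area, which is now done by the truncation. It gives every non-constant disk Maslov index at least two, which is (A3). Finally, it shows that sphere bubbling has codimension two. For spheres with $c_1\geq1$ that argument is unchanged. Simple spheres with $c_1=0$ are isolated, since $\dim X=6$. Together with their multiple covers they sweep out a set of codimension four that is disjoint from $L$, so a generic one-parameter family of curves misses them. Bubbles that carry an interior marked point also have codimension two, by the dimension count of \cite[Chapter 6]{mcduff-s}. As in that reference, we let $J'$ depend on the domain when defining the quantum product, and on the disks with two interior marked points that prove multiplicativity.

The same count excludes bubbling of disks of Maslov index two through a point, along a generic path of small perturbations. Hence $n_\beta$ does not depend on $J'$.
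\end{proof}

\subsection{Eigenvalues}

The following is a version of the observation of Auroux, Kontsevich, and Seidel that critical values of the disk potential are eigenvalues of quantum multiplication by $c_1$ \cite[Section 6]{auroux}.

\begin{corollary}\label{cor:eigen}
Let $(X,L,J)$ be admissible. Let $\varrho:H_2(X,L)\rightarrow\Bbbk[[T]]^\times$ be a homomorphism satisfying
\begin{equation}\label{eq:critical}
\sum_\beta n_\beta\,T^{\omega(\beta)}\varrho(\beta)\,\dd\beta=0.
\end{equation}
Then, for each $\alpha\in H^2(X,L;\ZZ)$, the series
\[
c=\sum_\beta n_\beta\,\alpha(\beta)\,T^{\omega(\beta)}\varrho(\beta)
\]
is an eigenvalue of quantum multiplication by $\alpha$ on $H^*(X;\Bbbk)[[T]]$, where spheres are weighted by $T^{\omega}\varrho$.
\end{corollary}

\begin{proof}
Change coefficients to $\Bbbk[T]/T^E$ by $e^\beta\mapsto T^{\omega(\beta)}\varrho(\beta)$. By (\ref{eq:critical}), the differential vanishes on $H^1(L)$. Products of these classes span $C$, so $d=0$. The cohomology is thus a free module, and $\CO(\alpha)=c\cdot1$. If $\chi$ is the characteristic polynomial of quantum multiplication by $\alpha$, the Cayley--Hamilton theorem gives $\chi(c)\equiv0$ modulo $T^E$. This holds for every $E$.
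\end{proof}

\section{Toric cones}\label{sec:toric}

From now on, $W$ is a Liouville filling of $Y=Y_P$ with torsion first Chern class. Every Stein filling qualifies. Indeed, a Stein filling has the homotopy type of a three-complex, so
\begin{equation}\label{eq:stein}
H_2(W,Y;\ZZ)\cong H^4(W;\ZZ)=0.
\end{equation}
Thus $H^2(W;\QQ)$ injects into $H^2(Y;\QQ)$, where $c_1$ vanishes.

Write $v_j=(p_j,1)\in\ZZ^3$, let $\sigma$ be the cone spanned by the $v_j$, and let $o\in Z_P$ be the fixed point. Denote the third coordinate by $h:\ZZ^3\rightarrow\ZZ$.

\subsection{A partial compactification}

The construction depends on a primitive vector $\nu\in\ZZ^2$. Choose coordinates in which $\nu=(0,1)$, and a lattice square $P'$ with horizontal and vertical sides that contains $P$ in its interior.

\begin{lemma}\label{lem:fan}
There is a convex piecewise linear function $\varphi:P'\rightarrow\RR_{\geq0}$, integral at lattice points, whose zero set is $P$ and whose other domains of linearity are unimodular triangles.
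\end{lemma}

\begin{proof}
Start with the largest convex function that equals $0$ on $P$ and $1$ at the corners of $P'$. Take the lattice points of $P'\setminus P$ in turn. At each one, lower the value by a small rational number and pass to the lower convex hull. This cones off the cells containing that point and leaves the other cells unchanged. In the end, every cell other than $P$ is a triangle. Since the edges of $P$ are primitive, these triangles contain no lattice points other than their vertices, and so they are unimodular. Finally, clear denominators.
\end{proof}

Extend $\varphi$ over the half-strip above $P'$, with a large integer slope $\rho$ in the direction $\nu$. The cones over the domains of linearity form a fan $\Sigma$ with convex support. Its rays are generated by the $v_j$, by the vectors $(p,1)$ with $p\in(P'\setminus P)\cap\ZZ^2$, and by $v_\infty=(0,1,0)$. We call the rays other than the $v_j$ \emph{new}. The toric variety $Z$ of $\Sigma$ is smooth away from $o$, and $Z_P$ is the complement of the new divisors $D_v$. Write $D=D_{v_\infty}$.

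Set $\lambda_{(p,1)}=\varphi(p)$ and $\lambda_{v_\infty}=\rho$. K\"ahler reduction \cite{b-g-l} gives an invariant K\"ahler form $\omega$ on $Z\setminus o$, whose moment map $\Phi$ extends continuously to $Z$ with image
\[
\{u\in\RR^3\mid\la u,v\ra+\lambda_v\geq0\text{ for all rays }v\}.
\]
Let $L=\Phi^{-1}(0,0,\rho)$, so that $H_1(L)=\ZZ^3$. Each ray $v$ determines a chart $\CC\times(\CC^*)^2$. The disks in the first factor with boundary on $L$ are called \emph{basic}. Their class $\beta_v$ has boundary $v$. They are regular, and they count with sign $+1$ \cite{cho-o}. Write $\beta_j=\beta_{v_j}$. By the Thom isomorphism, $H_2(Z\setminus o,L)$ is free on the $\beta_v$, and $H_2(Z_P\setminus o,L)$ is free on the $\beta_j$.

Since $\lambda_{v_j}=0$, the form $\la\Phi,d\vartheta\ra$, written in angle coordinates $\vartheta\in\RR^3/\ZZ^3$, is a smooth primitive of $\omega$ on $Z_P\setminus o$. Near $o$ the moment image is the dual cone $\sigma^\vee$, and so a punctured neighborhood of $o$ is the negative end of the symplectization of $Y$ \cite{lerman}. Remove a small neighborhood of $o$ and glue in a rescaled copy of $W$. Applied to $Z_P\subset Z$, this produces symplectic manifolds
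\[
U\subset X.
\]
The manifold $U$ is exact and deformation retracts onto $W$.

\subsection{The almost-complex structure}

Let $J$ be the toric complex structure outside $W$, extended compatibly over $W$. For a non-zero $m\in\sigma^\vee\cap\ZZ^3$, the character $\chi^m$ is a regular function on $Z_P$ that vanishes at $o$. Normalize it to have modulus one on $L$. These characters are products of finitely many among them, so we may take $W$ so small that all of them have modulus less than $\frac12$ on the removed neighborhood. Extend each one smoothly over $W$, keeping this bound.

If $m$ is non-negative on all of $\Sigma$, then $\chi^m$ is defined on all of $X$. This applies in particular to $m=h$.

\begin{lemma}\label{lem:winding}
Let $u$ be a nodal $J$-curve of class $\beta$ that meets $L$ and lies in the domain of $\chi^m$. Then $\la m,\dd\beta\ra\geq0$. If equality holds, then $\chi^m\circ u$ is a constant of modulus one.
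\end{lemma}

\begin{proof}
The function $g=\chi^m\circ u$ is holomorphic wherever $|g|>\frac12$, so $|g|\leq1$ by the maximum principle. The winding number $\la m,\dd\beta\ra$ counts the preimages of a generic point of the annulus $\frac12<|w|<1$, each with positive sign. If it is zero, the open mapping theorem shows that $g$ is constant on every component on which $|g|$ exceeds $\frac12$ somewhere. The domain is connected and $|g|$ attains the value one, so $g$ is constant.
\end{proof}

\begin{lemma}\label{lem:admissible}
For $\beta\in H_2(X,L)$,
\begin{equation}\label{eq:indexarea}
\mu(\beta)=2h(\dd\beta)+2\,D\cdot\beta,\qquad
\omega(\beta)=\rho\,h(\dd\beta)+\sum_{v\text{ new}}\lambda_v\,D_v\cdot\beta.
\end{equation}
The triples $(X,L,J)$ and $(U,L,J)$ are admissible, and $L$ is monotone in $U$.
\end{lemma}

\begin{proof}
The area formula is Stokes' theorem. For the index, multiply the invariant holomorphic volume form of the open orbit by $\chi^h$. The result has a simple pole along $D$ and no other zeros or poles, and its phase on $L$ is that of $\chi^h$. Since $c_1(W)$ is torsion and $H^1(Y;\QQ)=0$, a tensor power of this form extends over $W$ without zeros. This proves (\ref{eq:indexarea}). Monotonicity in $U$ and (A4) follow.

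The fans of $Z_P$ and $Z$ have convex support. On each of $U$ and $X$, finitely many of the functions $\chi^m$ therefore define a proper map to an affine space. The maximum principle gives (A1).

The divisor $D$ is the minimal resolution of a surface singularity of type $A$. Its compact curves are toric. Their wall relations have the form $v'+v''=2v$, for three consecutive lattice points on the top side of $P'$. These relations do not involve $v_\infty$, so the curves have intersection number zero with $D$. Every other sphere or disk meets $D$ non-negatively. Thus all spheres have $c_1\geq0$, and all disks with $h(\dd\beta)>0$ have $\mu\geq2$.

By Lemma \ref{lem:winding}, any other nodal curve meeting $L$ has $h(\dd\beta)=0$ and lies in $\{|\chi^h|=1\}$. This set is contained in the chart $\CC\times(\CC^*)^2$ of the ray $v_\infty$. That chart contains no spheres, and its non-constant disks represent positive multiples of $\beta_{v_\infty}$. This proves (A2) and (A3).
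\end{proof}

\subsection{The potentials}

Fix $\alpha\in H^2(U,L;\ZZ)$, and write $\alpha_j=\alpha(\beta_j)$. Let $A=\CC[t^{\pm1}]$. For $p\in\ZZ^2$, let $\bx^p$ be the corresponding monomial in $x$ and $y$. A class of Maslov index two in $U$ has $\dd\beta=(p(\beta),1)$. Define
\[
f=\sum_\beta n_\beta\,t^{\alpha(\beta)}\,\bx^{p(\beta)}\in A[x^{\pm1},y^{\pm1}].
\]
Thus $zf$ is the disk potential of $L\subset U$, twisted by $\alpha$. See \cite{galkin-m} for a result similar to the next Lemma, for toric degenerations.

\begin{lemma}\label{lem:newton}
Every disk of Maslov index two in $U$ has $p(\beta)\in P$, and those with $p(\beta)=p_j$ are basic. In particular, $f$ has Newton polygon $P$, and the coefficient of $\bx^{p_j}$ is $t^{\alpha_j}$. The polynomial $f$ does not depend on $\nu$ or on the other choices made above.
\end{lemma}

\begin{proof}
Lemma \ref{lem:winding} gives $\dd\beta\in\sigma$, that is, $p(\beta)\in P$. If $\dd\beta=v_j$, then all characters with $m\in\sigma^\vee\cap v_j^\perp$ are constant of modulus one on the disk. The disk therefore lies in a line $\CC\times\{\mathrm{pt}\}$ in the chart of $v_j$, and it is basic. By Gromov compactness and the regularity of basic disks, a small perturbation of $J$ creates no new classes and only isotopes the families of basic disks.

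Now take two sets of choices. Using the action of the complex torus, assume that $L$ is the same orbit in $Z_P$ for both. Interpolate linearly between the two K\"ahler forms on $Z_P\setminus o$. Along this path, the moment map sends $o$ to zero and $L$ to a positive multiple of $h$. Shrinking $W$ by the Liouville flow, we may carry out the gluing along the whole path. We obtain a family of monotone tori whose disks stay in a compact set, and so the numbers $n_\beta$ are constant.
\end{proof}

By the Mayer--Vietoris sequence of the cover $X=U\cup(X\setminus W)$, the class $\alpha$ extends to a class in $H^2(X,L;\ZZ)$ that vanishes on $\beta_v$ for every new $v$. We keep the name $\alpha$ for this extension.

\begin{lemma}\label{lem:potential}
Weight the disks in $X$ by $t^{\alpha(\beta)}T^{\omega(\beta)}$, and by the monomial in $x,y,z$ with exponent $\dd\beta$. The resulting disk potential is
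\[
T^\rho\,(z\tilde f+y),\qquad\text{where}\quad\tilde f\in A[x^{\pm1},y^{\pm1}][[T]]\quad\text{and}\quad\tilde f\equiv f\pmod T.
\]
\end{lemma}

\begin{proof}
A class with $n_\beta\neq0$ is represented by a nodal $J$-curve of Maslov index two. By the proof of Lemma \ref{lem:admissible}, this curve has exactly one non-constant disk component, and $h(\dd\beta)$ is $0$ or $1$. If $h(\dd\beta)=0$, the curve is a basic disk of class $\beta_{v_\infty}$. These disks contribute $T^\rho y$.

If $h(\dd\beta)=1$, then (\ref{eq:indexarea}) and positivity of intersections show that the disk component has area at least $\rho$, with equality exactly when it lies in $U$. Sphere components add positive area. The curves of area $\rho$ are therefore the disks counted by $f$. Only finitely many classes contribute to each power of $T$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

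Let $K=\CC(t)$, with algebraic closure $\overline K$. Factor $f$ into irreducibles over $\overline K$. The Newton polygons of the factors have Minkowski sum $P$, up to translation. Each oriented edge $e_j$ is primitive, so it belongs to exactly one of them. The factors are therefore distinct, and they are indexed by the blocks $B$ of a partition $\Pi_\alpha$ of $\{1,\dots,N\}$.

Normalize each factor $f_B$ so that its lexicographically lowest term in $\bx$ is $1$, and let $P_B$ be its Newton polygon. The polygons are distinct, so the Galois group of $K$ fixes each $f_B$. By Gauss's lemma, the coefficients of $f_B$ lie in $A$. Restricting the factorization to the edge $e_j$, for $j\in B$, shows that
\begin{equation}\label{eq:ratio}
\text{the coefficients of $f_B$ at the end and the start of $e_j$ have ratio }t^{\alpha_{j+1}-\alpha_j}.
\end{equation}

Let $V\subset\QQ^N$ be the image of $H^2(U,L;\QQ)$ under evaluation on $\beta_1,\dots,\beta_N$. We bound $V$ from below and from above.

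\begin{proposition}\label{prop:lower}
For every $\alpha$, the codimension of $V$ is at most $|\Pi_\alpha|-1$.
\end{proposition}

\begin{proposition}\label{prop:rigid}
For every $\alpha$ and every $B\in\Pi_\alpha$, there are $\xi_B\in\QQ^2$ and constants $c_m\in\CC$ such that
\[
f_B=\sum_{m\in P_B\cap\ZZ^2}c_m\,t^{\la\xi_B,m\ra}\,\bx^m.
\]
\end{proposition}

In other words, twisting by $\alpha$ only translates the components of the curve $f=0$ inside the torus. Step I proves Proposition \ref{prop:lower} and Step II proves Proposition \ref{prop:rigid}.

\subsection{Step I}

We count factors by counting closed one-forms, following Ruppert and Gao \cite{ruppert, gao}.

\begin{lemma}\label{lem:ruppert}
Let $g_1,g_2\in\overline K[x^{\pm1},y^{\pm1}]$ be supported in $P$. If
\[
\eta=\frac{g_1\,d\log y-g_2\,d\log x}{f}
\]
is closed, then it is a $\overline K$-linear combination of $d\log x$, $d\log y$, and the forms $d\log f_B$.
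\end{lemma}

\begin{proof}
The residue of a closed form with a simple pole along the irreducible curve $f_B=0$ is a constant $r_B$. Subtract $\sum r_B\,d\log f_B$ from $\eta$. The numerators remain supported in $P$, and they become divisible by $f$. Comparing Newton polygons, they are constant multiples of $f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $s=|\Pi_\alpha|$, and take cohomology with coefficients in $\overline K$. For $b\in H^3(U,L)$, define
\[
(g_1,g_2,g_3)=\sum_\beta a_\beta(b)\,t^{\alpha(\beta)}\,\bx^{p(\beta)}.
\]
These polynomials are supported in $P$, by Lemma \ref{lem:newton}. Apply Lemma \ref{lem:semipositive} to $U$ with $E>2\rho$. The fact that $\sum a_\beta(b)e^\beta$ is a cocycle reads
\[
g_1\,x\dd_xf+g_2\,y\dd_yf+g_3f=0.
\]
Equation (\ref{eq:divfree}) reads
\[
x\dd_xg_1+y\dd_yg_2+g_3=0.
\]
Eliminating $g_3$ gives $x\dd_x(g_1/f)+y\dd_y(g_2/f)=0$. The form $\eta_b$ built from $g_1$ and $g_2$ is therefore closed. By Lemma \ref{lem:ruppert}, the linear map $b\mapsto\eta_b$ has rank at most $s+2$.

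Suppose that $\eta_b=0$. Then all three $g_i$ vanish, and their vertex coefficients give $a_{\beta_j}(b)=0$ for all $j$. We claim that $b$ restricts to zero in
\[
H^3(U\setminus W,L)\cong H^3(Z_P\setminus o,L).
\]
The one-dimensional orbits have real codimension four, so restriction to their complement is injective in degree three. The open orbit retracts onto $L$. The Thom isomorphism thus embeds this group in $\bigoplus_jH^1(O_j)$, where $O_j$ is the two-dimensional orbit of $v_j$. The $j$th component of $b$ is its integral over the basic disks of class $\beta_j$, and $a_{\beta_j}(b)$ is, up to sign, the pull-back of this component to $L$. This pull-back is injective, which proves the claim. Hence the restriction map
\[
H^3(U,L)\longrightarrow H^3(U\setminus W,L)
\]
has rank at most $s+2$.

The basic disks show that $H_i(L;\QQ)\rightarrow H_i(U\setminus W;\QQ)$ vanishes for $i>0$. The two groups above are therefore extensions of $H^3(W)$ and of $H^3(Y)$ by the same three-dimensional space $H^2(L)$. So $H^3(W)\rightarrow H^3(Y)$ has rank at most $s-1$. By Poincar\'e--Lefschetz duality, this rank is the dimension of
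\begin{equation}\label{eq:kernel}
\ker\big(H_2(Y;\QQ)\rightarrow H_2(W;\QQ)\big)=\ker\big(\QQ^N\rightarrow H_2(U,L;\QQ)\big).
\end{equation}
The space $V$ is the annihilator of this kernel.
\end{proof}

\subsection{Step II}

\subsubsection{Lemmas bounding valuations}

Let $\theta=t\dd_t$. This derivation extends uniquely to $\overline K$. It then acts coefficientwise on the algebraically closed field
\[
\Lambda=\bigcup_{n\geq1}\overline K((T^{1/n})).
\]
Denote the $T$-adic valuation on $\Lambda$ by $ev$. Clearly $ev(\theta w)\geq ev(w)$.

\begin{lemma}\label{lem:valuation}
Let $w\in\overline K[[T]]$ have constant term $w_0$. Suppose that $w$ is integral over $A[[T]]$ and that $\theta w$ is integral over $A((T))$. Then $\theta w_0$ is integral over $A$.
\end{lemma}

\begin{proof}
Let $F$ be the fraction field of $A[[T]]$, and let $\overline F\subset\Lambda$ be its algebraic closure. The derivation $\theta$ preserves $F$. Its extension to $\overline F$ is unique, and so commutes with the Galois group. Every conjugate of $\theta w$ therefore has the form $\theta w'$, for a conjugate $w'$ of $w$. Since $w'$ is integral over $A[[T]]$,
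\[
ev(\theta w')\geq ev(w')\geq0.
\]
The ring $A((T))$ is regular, hence integrally closed, so it contains the coefficients of the minimal polynomial of $\theta w$. We have just seen that these coefficients have non-negative valuation. They thus lie in $A[[T]]$, and we may set $T=0$.
\end{proof}

\begin{lemma}\label{lem:constant}
Choose coordinates on $\ZZ^2$ in which no edge of $P$ is vertical. Let $(x_0,y_0)\in(\overline K^\times)^2$ be a point at which
\begin{equation}\label{eq:polar}
f=\dd_xf=0,\qquad\dd_yf\neq0,\qquad\dd_x^2f\neq0.
\end{equation}
Then $\theta y_0/y_0\in\CC$.
\end{lemma}

\begin{proof}
Construct $X$ using $\nu=(0,1)$. With $z_0=-1/\dd_yf(x_0,y_0)$, the point $(x_0,y_0,z_0)$ is a critical point of $zf+y$. Its Hessian determinant is $-z_0\,\dd_x^2f\,(\dd_yf)^2\neq0$. By Hensel's lemma, it lifts to a critical point
\[
(\tilde x,\tilde y,\tilde z)\in(\overline K[[T]]^\times)^3
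\]
of $z\tilde f+y$. At this point $\tilde f=\dd_x\tilde f=0$, and the critical value is $\tilde y$. Differentiating the critical value gives
\[
\theta\tilde y=\tilde z\,(\theta\tilde f)(\tilde x,\tilde y).
\]
By Lemma \ref{lem:potential} and Corollary \ref{cor:eigen}, the series $T^\rho\,\theta\tilde y$ is an eigenvalue of quantum multiplication by $\alpha$. Spheres have no boundary, so their weights are $t^\alpha T^\omega$, and this operator has entries in $A[[T]]$. Thus $\theta\tilde y$ is integral over $A((T))$.

We next show that $\tilde y$ and $\tilde y^{-1}$ are integral over $A[[T]]$. View $f$ and $x\dd_xf$ as sections of the ample line bundle on the projective toric surface of $P$, over $\operatorname{Spec}A$. On the divisor of the edge $e_j$ they restrict to
\[
M_j+M_{j+1}\qquad\text{and}\qquad q_jM_j+q_{j+1}M_{j+1},
\]
where $M_j=t^{\alpha_j}\bx^{p_j}$ and $q_j$ is the first coordinate of $p_j$. Since $q_j\neq q_{j+1}$, they have no common zero on this divisor. Their common zero scheme is therefore both proper and affine over $\operatorname{Spec}A$, hence finite. It follows that the $T$-adically complete algebra
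\[
A[x^{\pm1},y^{\pm1}][[T]]\big/(\tilde f,\dd_x\tilde f)
\]
is finite over $A[[T]]$, because its reduction modulo $T$ is finite over $A$. Evaluating at $(\tilde x,\tilde y)$ proves the assertion.

Lemma \ref{lem:valuation} now shows that $\theta y_0$ is integral over $A$. The same is true of $y_0^{-1}$. Consider
\[
\frac{\theta y_0}{y_0}=\frac{d\log y_0}{d\log t}
\]
as a meromorphic function on the compact Riemann surface of $K(y_0)$. By integrality, it has no poles where $t\in\CC^*$. Where $t$ is $0$ or $\infty$, the denominator has a simple pole and the numerator has at most a simple pole. The function is holomorphic everywhere, and so it is constant.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:rigid}}

If $P_B$ is a segment, the statement follows from (\ref{eq:ratio}). Assume that $P_B$ is two-dimensional. The logarithmic Gauss map
\[
[x\dd_xf_B:y\dd_yf_B]
\]
is non-constant on the curve $f_B=0$ over $\overline K$. Otherwise, a non-trivial linear combination of its two entries would be a constant multiple of $f_B$, and $P_B$ would lie on a line. All but finitely many values of this map are therefore attained at a point where the map is unramified and the whole curve $f=0$ is smooth. So, for all but finitely many primitive $\nu$, the curve $f_B=0$ has a point that satisfies (\ref{eq:polar}) in coordinates with $\nu=(0,1)$.

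Now regard $f_B=0$ as an irreducible surface $S\subset(\CC^*)^3$, with Gauss map
\[
\gamma=[\theta f_B:x\dd_xf_B:y\dd_yf_B]:S\dashrightarrow\CC P^2.
\]
The point $(x_0,y_0)$ just found defines a curve in $S$. Differentiating $f_B(t,x_0,y_0)=0$ shows that
\[
\gamma=[-\theta y_0/y_0:0:1]
\]
along this curve. By Lemma \ref{lem:constant}, the curve is contracted by $\gamma$. As $\nu$ varies we obtain infinitely many distinct curves. A dominant rational map of surfaces contracts only finitely many, so the image of $\gamma$ is a curve.

It is known that a degenerate Gauss map forces invariance under a subtorus; compare \cite{franecki-k}. We include the argument. Write $\zeta=(\log t,\log x,\log y)$. Near a general point of $S$, the Gauss map lifts to a vector $\gamma(u)\in\CC^3$ that depends on a single local coordinate $u$, with $\gamma$ and $\gamma'$ independent. Differentiating the identity $\gamma(u)\cdot d\zeta=0$ on $S$ gives
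\[
du\wedge(\gamma'(u)\cdot d\zeta)=0.
\]
Each fiber of $u$ is thus a straight line in the coordinates $\zeta$, with direction $\gamma\times\gamma'$. It is also an open subset of an algebraic curve. Taking the residue of $d\zeta$ at a puncture of that curve shows that its direction is rational. By continuity, the direction does not depend on $u$.

Hence $S$ is tangent to a non-zero vector field $k_0\theta+k_1x\dd_x+k_2y\dd_y$ with rational constants $k_i$. This vector field sends $f_B$ to a constant multiple of itself. The multiple is zero, because $f_B$ has constant term $1$. All exponents of $f_B$ therefore lie in the plane orthogonal to $(k_0,k_1,k_2)$. Since $P_B$ is two-dimensional, $k_0\neq0$. Take $\xi_B=-(k_1,k_2)/k_0$.\qed

\subsection{Finishing the proof}

\begin{proposition}\label{prop:simplices}
There is a partition $\Pi$ such that $\Pi_\alpha=\Pi$ whenever $(\alpha_1,\dots,\alpha_N)$ lies outside finitely many proper subspaces of $V$. Each $P_B$ with $B\in\Pi$ is a segment or a triangle, and $\Pi$ is the only partition whose classes $\kappa_B$ span the annihilator of $V$.
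\end{proposition}

\begin{proof}
For a partition $\Pi$ arising from a Minkowski decomposition of $P$, let $V_\Pi$ be the space of vectors $a\in\QQ^N$ for which there are $\xi_B\in\QQ^2$ with
\[
a_{j+1}-a_j=\la\xi_B,e_j\ra\qquad\text{for all }B\in\Pi\text{ and }j\in B.
\]
Its dimension is $1+\sum_B\dim P_B$, and it annihilates every $\kappa_B$. By (\ref{eq:ratio}) and Proposition \ref{prop:rigid}, the vector $(\alpha_j)$ lies in $V_{\Pi_\alpha}$.

Call $\alpha$ \emph{generic} if $(\alpha_j)$ lies in no $V_\Pi$ that fails to contain $V$. For generic $\alpha$ and $\Pi=\Pi_\alpha$, we have $V\subset V_\Pi$. Proposition \ref{prop:lower} then gives
\[
1+\sum_{B\in\Pi}(|B|-1)=N-(|\Pi|-1)\leq\dim V\leq1+\sum_{B\in\Pi}\dim P_B.
\]
But $|B|-1\geq\dim P_B$, with equality only for segments and triangles. So equality holds throughout. In particular $V=V_\Pi$, and $V$ has codimension $|\Pi|-1$.

The kernel of the map $\QQ^N\rightarrow\QQ^N$ given by $(k_j)\mapsto\sum k_j(\beta_{j+1}-\beta_j)$ consists of the constant vectors. The $\kappa_B$ therefore span a space of dimension $|\Pi|-1$, which must be the annihilator of $V$. Its preimage under this map consists of the vectors that are constant on blocks. Hence $V$ determines $\Pi$.
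\end{proof}

It remains to show that the triangles are unimodular when $W$ is Stein. For this we use Corollary \ref{cor:eigen} in positive characteristic.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $W$ be a Stein filling. By (\ref{eq:stein}), the classes $\beta_j$ generate $H_2(U,L;\ZZ)$. Every integral vector in $V$ therefore comes from an integral class $\alpha$. Let $G_B\subset\ZZ^2$ be the group generated by the edges of $P_B$. Since $V=V_\Pi$, we may prescribe the elements
\[
\xi_B\in G_B^\vee=\operatorname{Hom}(G_B,\ZZ)
\]
independently. If $P_B$ is a triangle, then $G_B^\vee/\ZZ^2$ is finite, and it is cyclic because $G_B$ contains a primitive vector. Choose $\alpha$ so that
\begin{enumerate}
\item $\xi_B$ generates $G_B^\vee/\ZZ^2$ for each triangle $P_B$,
\item $\la\xi_B-\xi_{B'},e_j\ra\neq0$ for each triangle $P_B$, each $B'\neq B$, and each $j\in B'$, and
\item $\alpha$ is generic.
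\end{enumerate}
This is possible, since the first condition holds on a coset of a sublattice of finite index, and the others exclude finitely many proper subspaces.

Let $P_B$ be a triangle and let $m$ be an exponent of $f_B$. The coefficients of $f_B$ lie in $A$, so Proposition \ref{prop:rigid} gives $\la\xi_B,m\ra\in\ZZ$. By (1), $m$ pairs integrally with all of $G_B^\vee$. So $m$ lies in $G_B\cap P_B$, which is the set of vertices of $P_B$. Using (\ref{eq:ratio}), we conclude that $f$ is a monomial with coefficient $1$ times
\begin{equation}\label{eq:product}
\prod_{B\in\Pi}f_B,\qquad f_B=\sum_{m\text{ vertex of }P_B}t^{\la\xi_B,m\ra}\,\bx^m.
\end{equation}
This is an identity with integer coefficients.

Suppose that, for some triangle $P_B$, the index $r=[\ZZ^2:G_B]$ is divisible by a prime $\ell$. The three vertices $m$ of $P_B$ then satisfy a non-trivial relation
\[
\sum w_m=0,\qquad\sum w_mm=0,\qquad w_m\in\FF_\ell.
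\]
No $w_m$ is zero, since the edges are primitive. Recall that $0$ is a vertex, and scale so that $w_0=1$. Choose $\bx_0\in(\overline\FF_\ell^\times)^2$ with $\bx_0^m=w_m$ at each vertex. For $u\in\overline\FF_\ell^\times$, set
\[
t=u^r,\qquad\bx=u^{-r\xi_B}\,\bx_0,\qquad z=1.
\]
At this point the three monomials of $f_B$ take the values $w_m$. Thus $f_B$, $\dd_xf_B$, and $\dd_yf_B$ all vanish, and we have a critical point of $zf$ over $\overline\FF_\ell$. By (2), every other factor in (\ref{eq:product}) becomes a non-zero Laurent polynomial in $u$. Choose $u$ so that none of them vanishes. Then $\theta f$ is a non-zero multiple of
\[
\theta f_B=\sum_mw_m\la\xi_B,m\ra\in\FF_\ell.
\]
The homomorphism $\xi\mapsto\sum w_m\la\xi,m\ra$ is non-zero on $G_B^\vee$, because the two non-zero vertices form a basis of $G_B$. It vanishes on $\ZZ^2$. By (1), it does not vanish on $\xi_B$.

Apply Corollary \ref{cor:eigen} to $U$, with $\Bbbk=\overline\FF_\ell$ and with $\varrho$ defined by this point. Quantum multiplication by $\alpha$ has the non-zero eigenvalue $T^\rho\,\theta f$. But $U$ is exact, so quantum multiplication by $\alpha$ is the cup product, which is nilpotent. This is a contradiction, and so every triangle $P_B$ is unimodular.
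\end{proof}

\section{Minkowski decompositions}\label{sec:minkowski}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
By (\ref{eq:kernel}), the kernel in question is the annihilator of $V$. A Minkowski decomposition is determined, up to translations, by its partition of the edges. Existence and uniqueness thus follow from Proposition \ref{prop:simplices}.

If $W$ is Stein, we have just seen that the triangles are unimodular. By (\ref{eq:stein}), the map $H_2(Y;\QQ)\rightarrow H_2(W;\QQ)$ is surjective. Its source has dimension $N-3$ and its kernel has dimension $s-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ypq}]
We have $b_2(Y_P)=N-3$, and $\pi_1(Y_P)$ is the quotient of $\ZZ^2$ by the edge vectors. So $P$ is a quadrilateral whose edges generate $\ZZ^2$. By Theorem \ref{thm:liouville}, its four edges split into blocks of size two or three. Hence $P$ is a parallelogram, and it is equivalent to the unit square. This is the polygon of the ordinary double point. The polygon of $Y^{p,q}$ has area $p>1$ \cite{martelli-s}.
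\end{proof}

\begin{remark}
Setting $t=1$ in (\ref{eq:product}) computes the disk potential of $L$ in every Stein filling. The answer is the product that Lau obtained for Altmann's smoothings \cite{lau}.
\end{remark}

\begin{example}
The unit circle bundles in the canonical bundles of the five toric del Pezzo surfaces are links $Y_P$. The polygon of $\CC P^1\times\CC P^1$ is a sum of two segments. That of the two-point blow-up of $\CC P^2$ is the sum of a segment and a unimodular triangle. The hexagon of the three-point blow-up is both a sum of three segments and a sum of two unimodular triangles, so each of its Stein fillings has $b_2=1$ or $b_2=2$. The remaining two circle bundles, over $\CC P^2$ and over its one-point blow-up, are not Stein fillable.
\end{example}

\begin{example}
Let $P$ be the sum of a horizontal unit segment and the triangle with vertices $(1,0)$, $(0,1)$, and $(-1,-1)$. The link is simply connected. This is the only decomposition of $P$ into segments and triangles, and the edges of the triangle generate a subgroup of index three. So $Y_P$ is not Stein fillable, and the proof detects this in characteristic three.
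\end{example}

\end{document}
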